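\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\cc}{\mathcal C}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\inv}{^{-1}}
\newcommand{\fo}{\mathrm{fo}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
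\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tw}{tw}

\title[Asymptotics for mapping classes by type]{Asymptotics for the number of finite-order and reducible mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lattice point counting for the mapping class group of a finite-type surface whose Teichm\"uller space has dimension $h\ge 4$. Dowdall and Masur showed that, on a closed surface, the numbers of finite-order and of reducible elements moving a point distance at most $R$ have exponential growth rates $h/2$ and $h-1$. We prove that these numbers are asymptotic to constant multiples of $e^{hR/2}$ and $e^{(h-1)R}$, with or without punctures. We also prove that the count for every non-central conjugacy class is asymptotic to a constant multiple of $e^{hR/2}$, and we express the constant in terms of Thurston measure. This answers several questions of Dowdall and Masur. The main tool is a decomposition of Teichm\"uller geodesics into cells, which shows that the elements responsible for the failure of hyperbolic behavior are exponentially rare.
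\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lattice point counting}
Our aim is to find the exact asymptotic number of mapping classes of each non-generic Nielsen--Thurston type in a large ball of Teichm\"uller space. Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures, and put $\xi(S)=3g-3+p$ and $h=2\xi(S)$. The mapping class group $\Mod(S)$ acts on Teichm\"uller space $\T(S)$ preserving the Teichm\"uller metric $d$. For $x,y\in\T(S)$ let
\[\Lambda(x,y,R)=\{\phi\in\Mod(S)\mid d(\phi x,y)\le R\}.\]
Write $\Lambda_\fo$, $\Lambda_\red$ and $\Lambda_\psi$ for the subsets consisting of the finite-order elements, the (infinite-order) reducible elements, and the conjugates of a given element $\psi$.

Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} proved that $|\Lambda(x,y,R)|$ is asymptotic to a constant multiple of $e^{hR}$, and Maher \cite{Mah} proved that the proportion of pseudo-Anosov elements tends to $1$. The growth rates of the other two types were found by Dowdall and Masur, who attribute the finite-order problem to Mirzakhani.

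\begin{theorem}[Dowdall--Masur {\cite[Theorem 1.2]{DM}}]\label{thm:DM}
Suppose $S$ is closed of genus at least $2$. Given $x,y$ and $\delta>0$, there are $K_1,K_2>0$ such that for large $R$
\begin{align*}
K_1e^{hR/2}&\le|\Lambda_\fo(x,y,R)|\le K_2e^{(h/2+\delta)R},\\
K_1e^{(h-1)R}&\le|\Lambda_\red(x,y,R)|\le K_2e^{(h-1+\delta)R}.
\end{align*}
\end{theorem}

In \cite[\S1.5]{DM} they ask whether $\delta$ can be removed, whether there are precise asymptotics, and whether the finite-order lower bound holds on punctured surfaces. They point out that the analogous $\delta$ cannot be removed for multitwists. We answer all three questions positively.

\begin{theorem}\label{thm:main}
Let $S$ be any surface, closed or punctured, with $\xi(S)\ge2$. For all $x,y\in\T(S)$ there are constants $C_\fo(x,y),C_\red(x,y)\in(0,\infty)$ such that, as $R\to\infty$,
\[|\Lambda_\fo(x,y,R)|\sim C_\fo(x,y)\,e^{hR/2},\qquad |\Lambda_\red(x,y,R)|\sim C_\red(x,y)\,e^{(h-1)R}.\]
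\end{theorem}

\begin{remark}
When $\xi(S)=1$ the problem is the classical one for the modular group. The second assertion then fails, since the powers of Dehn twists already number at least a constant times $Re^{R}$; compare \cite{Han1}.
\end{remark}

The first assertion comes from a result on arbitrary conjugacy classes. Let $\mm$ be the Thurston measure on the space $\ML(S)$ of measured laminations, let $Z(\psi)$ be the centralizer of $\psi$, and set
\begin{align*}
\Theta(x,y)&=\mm\{\lambda\mid \Ext_x(\lambda)\Ext_y(\lambda)\le1\},\\
V(\psi)&=\mm\big(\{\lambda\mid i(\lambda,\psi\lambda)\le1\}/Z(\psi)\big).
\end{align*}
The measure of the quotient is taken in the orbifold sense; see \eqref{eq:V}.

\begin{theorem}\label{thm:conj}
Let $\xi(S)\ge2$. There is $\kappa>0$, depending only on $S$, such that for every non-central $\psi\in\Mod(S)$ we have $0<V(\psi)<\infty$ and, for all $x,y\in\T(S)$,
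\[|\Lambda_\psi(x,y,R)|\sim\kappa\,V(\psi)\,\Theta(x,y)\,e^{hR/2}.\]
\end{theorem}

This settles both parts of \cite[Question 1.8]{DM}; central elements must of course be excluded. Han \cite{Han1,Han2} had obtained the order of growth $e^{hR/2}$ for Dehn twists, for most multitwists, and for high powers of pseudo-Anosov elements. Honaryar \cite{Hon} found asymptotics for a related quantity, the number of conjugates of a pseudo-Anosov element whose axes meet a ball; the constant there also involves the Thurston measure of a quotient. For the corresponding problem in negative curvature see Parkkonen and Paulin \cite{PP}.

The constant in the reducible case is a sum over simple closed curves.

\begin{theorem}\label{thm:red}
Let $\xi(S)\ge2$ and $x,y\in\T(S)$. For every curve $\gamma$ the limit
\[c_\gamma(x,y)=\lim_{R\to\infty}e^{-(h-1)R}\,|\Stab(\gamma)\cap\Lambda(x,y,R)|\]
exists and is positive. The series $\sum_\gamma c_\gamma(x,y)$ converges, and its sum is the limit of $e^{-(h-1)R}|\Lambda_\red(x,y,R)|$.
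\end{theorem}

\subsection{Heuristics and hazards}
A typical large mapping class $f$ acts on laminations almost like a rank one map $a\mapsto i(\zeta,a)\lambda$. Then $f\psi f\inv$ acts almost like $a\mapsto i(\zeta,\psi\zeta)\,i(\lambda,a)\lambda$. If $\lambda$ and $\zeta$ are distributed according to Thurston measure, this leads directly to the formula in Theorem~\ref{thm:conj}.

This reasoning only sees conjugates $f\psi f\inv$ with $d(x,fx)\le R/2+O(1)$. There are others, because $i(\zeta,\psi\zeta)$ can be very small. For instance, \cite[\S3]{DM} exhibits finite-order elements of displacement $R$ all of whose fixed points are at distance about $R$ or more. We must show that such elements are negligible. An upper bound of the form $e^{(h/2+\delta)R}$ cannot do this, and does not even show that $V(\psi)$ is finite. We need an exponent strictly smaller than $h/2$ for the exceptional elements.

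\subsection{Summary of the proof}
We cut the geodesic from $x$ to $\phi x$ into \emph{cells}, using only the curves that stay short for a long time. A cell is a time interval together with a complementary component of these curves. If ``long'' is defined at a scale chosen by pigeonholing, then $\phi$ is determined, up to $e^{o(R)}$ possibilities, by the motion in the cells and the twisting about the curves.

When $\phi$ lies in a fixed conjugacy class, hyperbolicity of curve complexes shows that the motion in the cells occurs in matching pairs. This halves the exponent. Two further savings push it below $h/2$. First, the twists along each $\phi$--orbit of curves add up to nearly zero, so one of them is redundant. Second, geodesics making many brief visits to the thin part are exponentially rare. Hence the conjugates whose geodesics are thin half of the time have growth rate less than $h/2$. An arbitrary conjugate is obtained from one of these by a conjugation with bounded cancellation, and this justifies the heuristic above.

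For reducible elements, the same pairing shows that all but $e^{(h-2+o(1))R}$ of them fix a curve of length at most $e^{R/2}$. These are counted directly in Dehn--Thurston coordinates.

We do not use the theorems of \cite{DM} or their complexity length, but we owe several ideas to that paper. These are that motion in a subsurface $Y$ should be counted with exponent $\dim\T(Y)$, that annuli can be counted with exponent $1$, that half of the geodesic should determine a finite-order element, and that backtracking is limited along each orbit of subsurfaces. Other debts are noted where they arise.

\subsection{Questions}
Our argument gives no rate of convergence, and it does not settle the count of all multitwists, for which \cite{Han1,DM} give bounds $Re^{hR/2}$ and $e^{(h/2+\delta)R}$.

\begin{question}
Does Theorem~\ref{thm:main} hold with exponentially small relative error? What is the exact order of growth of the set of multitwists?
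\end{question}

\subsection{Outline}
Background is collected in \S\ref{sec:background}. Cells are introduced in \S\ref{sec:cells}, paired in \S\ref{sec:pairing}, and used for counting in \S\ref{sec:counting}. In \S\ref{sec:conjugators} we deduce that most conjugates have short conjugators. Section~\ref{sec:equi} makes the rank one approximation precise, and \S\ref{sec:stab} treats curve stabilizers. The main theorems are proved in \S\ref{sec:finish}.

\section{Background}\label{sec:background}

Fix $S$ with $\xi(S)\ge2$ and a basepoint $x_0\in\T(S)$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Implied constants may depend on $S$, on $x_0$, and on any objects declared fixed. Let $\T_\epsilon\subset\T(S)$ be the set of points at which every curve has hyperbolic length at least $\epsilon$.

\subsection{Subsurface projections}
A \emph{curve} is an essential simple closed curve up to isotopy. A \emph{domain} is an essential connected subsurface other than a pair of pants. For an annulus $V$, the symbol $\partial V$ denotes the core. We regard a nonannular domain $Y$ as a punctured surface and put $h_Y=2\xi(Y)$. We write $V\sqsubset Y$ if $V$ is nested in $Y$; for an annulus $V\ne Y$ this means that the core is essential in $Y$. We write $V\pitchfork W$ if $V$ and $W$ are neither disjoint nor nested.

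A \emph{marking} consists of a pants decomposition, its \emph{base}, and for each base curve a \emph{transversal} that meets it minimally and misses the other base curves. There are finitely many markings up to homeomorphism, and each has finite stabilizer. If the base of $\mu$ contains $\partial Y$, then $\mu$ restricts to a marking $\mu|_Y$ of $Y$.

Let $\pi_V$ be the projection to the curve complex $\cc(V)$, and let $d_V(a,b)$ be the diameter of $\pi_V(a)\cup\pi_V(b)$. A curve \emph{cuts} $V$ if its projection is nonempty. For $V\sqsubset W$, the maps $\pi_V$ and $\pi_V\pi_W$ agree up to $O(1)$.

\begin{theorem}[\cite{MM1,MM2,Beh}]\label{thm:MM}
The following hold with uniform constants.
\begin{enumerate}
\item Each $\cc(V)$ is hyperbolic, and the stable translation lengths of pseudo-Anosov maps on it are bounded away from zero.
\item (Bounded geodesic image.) If $V$ is properly nested in $W$ and every vertex of a geodesic in $\cc(W)$ cuts $V$, then the geodesic has bounded image in $\cc(V)$.
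\item If $V\pitchfork W$, then $\min\{d_V(\partial W,\mu),d_W(\partial V,\mu)\}=O(1)$ for all markings $\mu$.
\end{enumerate}
\end{theorem}

We identify a curve $c$ with its annulus. Algebraic intersection of arcs in the annular cover gives an integer $\tw_c(a,b)$, the \emph{relative twisting} \cite[\S2.4]{MM2}. Up to $O(1)$, it is invariant under mapping classes and satisfies $|\tw_c(a,b)|=d_c(a,b)$ and $\tw_c(a,b)+\tw_c(b,b')=\tw_c(a,b')$.

\subsection{Measured laminations}\label{sec:ML}
Laminations have compact support, and we include $0$ in $\ML(S)$. Put $|\lambda|_x=\Ext_x(\lambda)^{1/2}$ and $|\lambda|=|\lambda|_{x_0}$. By \cite{Ker,GM},
\begin{equation}\label{eq:ker}
e^{d(x,y)}=\max_{|\lambda|_x=1}|\lambda|_y,\qquad |\lambda|_x=\max_{|\zeta|_x=1}i(\lambda,\zeta).
\end{equation}
In particular
\begin{equation}\label{eq:int}
i(\lambda,\zeta)\le e^{d(x,y)}\,|\lambda|_x\,|\zeta|_y.
\end{equation}
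A curve of hyperbolic length $\ell$ has extremal length at most $e^{O(1+\ell)}$ \cite{Msk}. By Wolpert's lemma, hyperbolic lengths at $x$ and $y$ differ by a factor of at most $e^{2d(x,y)}$.

A pants decomposition gives Dehn--Thurston coordinates $(i(\lambda,c),q_c(\lambda))$, one pair for each pants curve $c$; see \cite{PH} and \cite[\S3]{Min}. After identifying $(0,q)$ with $(0,-q)$, they are homogeneous global coordinates on $\ML(S)$, and they are integral on curves. If $i(\lambda,c)=0$, then $|q_c(\lambda)|$ is the weight of $c$ in $\lambda$. The Dehn twist about $c$ adds $i(\lambda,c)$ to $q_c(\lambda)$. If $\mu$ is a fixed marking with this base, then $|q_c(\lambda)|$ is at most a constant times the intersection number of $\lambda$ with the base and the transversal to $c$. Finally, for curves $b$ crossing $c$,
\begin{equation}\label{eq:DT}
q_c(b)=i(b,c)\big(\tw_c(\mu,b)+O(1)\big).
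\end{equation}

Let $Y$ be a surface with $\xi(Y)\ge1$. The Thurston measure $\mm$ on $\ML(Y)$ is Lebesgue measure in train track charts, and so is homogeneous of degree $h_Y$. It is invariant under $\Mod(Y)$ and ergodic under the pure mapping class group $\PMod(Y)$ \cite{Mas2}. Almost every $\lambda$ is \emph{generic}, by which we mean that $i(\lambda,\zeta)=0$ only if $\zeta$ is a multiple of $\lambda$ \cite{Mas1}. We need the following form of Mirzakhani's curve counting theorem \cite{Mir}.

\begin{theorem}[{\cite[Theorem 8.1]{ES}}]\label{thm:ES}
Let $\Gamma$ be $\Mod(Y)$ or $\PMod(Y)$, and let $\mathbf c$ be a finite sum of curves that fill $Y$. As $T\to\infty$, the measures $T^{-h_Y}\sum_{f\in\Gamma}\delta_{f\mathbf c/T}$ on the space of geodesic currents converge vaguely to a positive multiple of $\mm$.
\end{theorem}

\subsection{Distance estimates}
For markings $\mu,\nu$ of $Y$ put $\rho(\mu,\nu)=\log i(\mu,\nu)$. A \emph{Bers marking} at $x$ has a greedily chosen shortest base and shortest transversals. Its base curves have bounded length, and the transversal to a base curve of length at least $e^{-u}$, where $u\ge1$, has length $O(u)$.

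\begin{theorem}[\cite{CR,R1}]\label{thm:dist}
If $\mu,\nu$ are Bers markings at $\epsilon$--thick points $x,y\in\T(Y)$, then $\rho(\mu,\nu)=d(x,y)+O_\epsilon(1)$. For each sufficiently large $K$ and all markings $\mu,\nu$, the number $1+\rho(\mu,\nu)$ is comparable, with constants depending on $K$, to
\[1+\sum_{V\text{ nonannular}}d_V(\mu,\nu)+\sum_{V\text{ annular}}\log d_V(\mu,\nu),\]
where both sums are over the domains $V\sqsubset Y$ with $d_V(\mu,\nu)\ge K$.
\end{theorem}

Thus $\rho$ satisfies the triangle inequality up to $O(1)$, and each of $\rho(\mu,\nu)$ and $\sup_Vd_V(\mu,\nu)$ is bounded in terms of the other. Using two thresholds, we also see that if $d_V(\mu,\nu)\le d_V(\mu_1,\nu_1)+d_V(\mu_2,\nu_2)+O(1)$ for all $V\sqsubset Y$, then
\begin{equation}\label{eq:subadd}
\rho(\mu,\nu)\lesssim1+\rho(\mu_1,\nu_1)+\rho(\mu_2,\nu_2).
\end{equation}
By \cite{ABEM}, or by Theorem~\ref{thm:ES},
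\begin{equation}\label{eq:ball}
\#\{\nu\mid\rho(\mu,\nu)\le r\}\lesssim e^{h_Yr},\qquad|\Lambda(x_0,x_0,r)|\lesssim e^{hr}.
\end{equation}

\subsection{Active intervals}
A \emph{segment} is a unit speed Teichm\"uller geodesic $G\colon[0,r]\to\T(S)$. We write $\mu_s$ for a Bers marking at $G(s)$ and abbreviate $d_V(\mu_s,\mu_t)$ to $d_V(s,t)$. The path $s\mapsto\pi_V(\mu_s)$ is coarsely continuous, and it is coarsely Lipschitz if $V$ is nonannular.

\begin{theorem}[Rafi \cite{R1,R2}]\label{thm:rafi}
For $s\le t\le t'$ and every domain $V$,
\begin{equation}\label{eq:noback}
d_V(s,t)+d_V(t,t')\le d_V(s,t')+O(1).
\end{equation}
For each sufficiently small $\epsilon>0$ there are $\epsilon'>0$ and $M_\epsilon$ as follows. Every curve $c$ has a possibly empty closed \emph{active interval} $I_c\subset[0,r]$, such that $c$ has length at most $\epsilon$ on $I_c$ and at least $\epsilon'$ off $I_c$. If $(s,t)$ misses $I_V=\bigcap_{c\in\partial V}I_c$, then $d_V(s,t)\le M_\epsilon$.
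\end{theorem}

Here $I_S=[0,r]$. Unless we say otherwise, $\epsilon$ is a fixed number $\epsilon_0$ below the Margulis constant. The curves active at time $s$ then belong to the base of $\mu_s$, and so
\begin{equation}\label{eq:total}
\textstyle\sum_c|I_c|\le hr/2.
\end{equation}

\subsection{Mapping class group}\label{sec:mcg}
See \cite{FM} for the following facts. The center of $\Mod(S)$ is the kernel of its action on curves. It is trivial unless $(g,p)$ is $(2,0)$ or $(1,2)$, when it has order two. There are finitely many conjugacy classes of finite-order elements.

Let $\sigma(\phi)$ be the canonical reducing system of $\phi$. There is $N=N(S)$ such that $\phi^N$ preserves each curve of $\sigma(\phi)$ and each component of $S\setminus\sigma(\phi)$, and is the identity or pseudo-Anosov on each component. Call a domain \emph{moving} if it is a pseudo-Anosov component, or the annulus about a curve of $\sigma(\phi)$ that borders no such component. In the second case $\phi^N$ twists nontrivially about the curve. Hence the stable translation length of $\phi^N$ on the curve complex of a moving domain is bounded below in terms of $S$. A curve that cuts no moving domain is fixed by $\phi^N$.

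Call $\phi$ \emph{principal} if $\sigma(\phi)$ is a single curve $\gamma_\phi$ and every component of $S\setminus\gamma_\phi$ other than a pair of pants is a pseudo-Anosov component. Such an element is reducible and fixes no other curve.

\section{Cells and shapes}\label{sec:cells}

\subsection{Cutting a segment}
Consider a segment $G\colon[0,r]\to\T(S)$ and a \emph{scale} $\tau\in[1,r]$. A curve $c$ is \emph{persistent} if $|I_c|\ge\tau$. Put
\[k=1+\#\{\text{persistent curves}\},\qquad A=\sum_{c\text{ persistent}}|I_c|,\qquad t_c=\tw_c(\mu_0,\mu_r).\]
The sum of $(k-1)\tau$ over all scales that are powers of two is at most $2\sum_c|I_c|$. So by \eqref{eq:total}, among any $j$ such scales there is one with
\begin{equation}\label{eq:scale}
(k-1)\tau\le hr/j.
\end{equation}

The \emph{cut times} are $0$, $r$ and the endpoints of the intervals of persistent curves. They divide $[0,r]$ into closed \emph{slices}. For a slice $J$, let $C_J$ be the multicurve of persistent curves $c$ with $J\subset I_c$.

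\begin{definition}
A \emph{cell} is a pair $(J,Y)$, where $J$ is a slice and $Y$ is a component of $S\setminus C_J$ other than a pair of pants. A \emph{piece} is a pair $([s,t],Y)$, where $[s,t]$ is a nondegenerate subinterval of a slice $J$, and $Y$ is a nonannular domain with $[s,t]\subset I_Y$ that no curve of $C_J$ cuts. The \emph{duration} of the piece is $t-s$ and its \emph{size} is $\rho(\mu_s|_Y,\mu_t|_Y)$. Its \emph{shape} is the triple $(Y,\mu_s|_Y,\mu_t|_Y)$ up to orientation-preserving homeomorphism.
\end{definition}

Subdividing the interval of a cell produces pieces. There are $O(k)$ cells. Cutting along a curve lowers complexity by one, so
\begin{equation}\label{eq:budget}
\sum_{\text{cells }(J,Y)}h_Y|J|=hr-2A.
\end{equation}

\begin{lemma}\label{lem:size}
\begin{enumerate}
\item In a piece $([s,t],Y)$, every curve essential in $Y$ has length at least $\epsilon_0'e^{-2\tau}$ throughout $[s,t]$, and the size is at most $t-s+O(\tau)$. Pieces of duration at most $\ell$ with domain homeomorphic to $Y$ have at most $e^{h_Y\ell+O(\tau)}$ shapes.
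\item If $0,r\notin I_c$, then $|t_c|\lesssim e^{|I_c|}$. If $G(0),G(r)\in\T_{e^{-u}}$ with $u\ge1$, then $|t_c|\le e^{|I_c|+O(u)}$ for every $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A curve essential in $Y$ is either not persistent or inactive in the interior of the slice. Wolpert's lemma gives the length bound. The curves of $\mu_s|_Y$ and $\mu_t|_Y$ therefore have extremal length at most $e^{O(\tau)}$ at $G(s)$ and $G(t)$ respectively. Now apply \eqref{eq:int} and \eqref{eq:ball}.

(2) If $I_c$ is empty, then $t_c=O(1)$. If $I_c=[s,t]$, then $|t_c|\le i(a,b)+O(1)$, where $a$ and $b$ are the transversals to $c$ in $\mu_s$ and $\mu_t$. At both times $c$ has length at least $\epsilon_0'$ in the first case, and at least $\min\{\epsilon_0',e^{-u}\}$ in the second. Apply \eqref{eq:int} again.
\end{proof}

\subsection{Reconstruction}
Suppose the cells are subdivided into $n$ pieces. List these slice by slice, and chronologically within each cell. List the persistent curves in the order in which their intervals end.

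\begin{lemma}\label{lem:assemble}
Given $\mu_0$, the list of shapes of the pieces, and the list of integers $t_c$ for the persistent curves, there are at most $e^{O(n+k)}$ possibilities for $\mu_r$.
\end{lemma}
\begin{proof}
We modify $\mu_0$ in stages, allowing some transversals to be missing. At the start of a slice $J=[s,t]$ we hold $\mu_s$ with the transversals to $C_J$ erased. There are three kinds of operation.

To pass through a piece, select its domain $Y$ among the components of $S\setminus C_J$. Then select a homeomorphism taking the first marking of the shape to the current marking of $Y$, and replace the latter by the image of the second marking. After all the pieces in $J$ we hold $\mu_t$ with the transversals to $C_J$ erased.

If $I_c$ ends at $t$, select $c$ in $C_J$ and restore its transversal. We know the base of $\mu_t$, and $\tw_c(\mu_0,\mu_t)=t_c+O(1)$ by Theorem~\ref{thm:rafi}. This leaves $O(1)$ choices.

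If the interval of a persistent curve begins, select that curve in the current base and erase its transversal.

There are at most $n+2k$ operations. Each has $O(1)$ outcomes, counting the choice of its kind.
\end{proof}

As a first application we bound the number of thin geodesics. Estimates of this type are due to Eskin and Mirzakhani \cite{EM} and to Eskin, Mirzakhani and Rafi \cite{EMR}. We give a proof of the version that we need.

\begin{proposition}\label{prop:thin}
There is $\epsilon_1>0$, depending only on $S$, such that the following holds for $0\le\theta\le\ell$ and $u\ge1$. Consider the segments of length $r\le\ell$ that have endpoints in $\T_{e^{-u}}$ and spend time at least $\theta$ outside $\T_{\epsilon_1}$. Their pairs $(\mu_0,\mu_r)$ lie in at most $\exp((h+\frac18)\ell-\theta+O(u))$ orbits of $\Mod(S)$.
\end{proposition}
\begin{proof}
Let $j$ be a large integer and put $\epsilon_1=\epsilon_0'\exp(-2^{j+1})$. If $r<2^j$, then $\rho(\mu_0,\mu_r)\le2^j+O(u)$ and \eqref{eq:ball} suffices. Otherwise choose $\tau\in\{2,4,\dots,2^j\}$ satisfying \eqref{eq:scale}. Only persistent curves can become shorter than $\epsilon_1$, so $A\ge\theta$.

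Record $\tau$, the topological type and the integer part of the duration of each cell, and the integer part of $|I_c|$ for each persistent curve. These integer parts form a list of $O(1+\ell/j)$ nonnegative integers with sum at most $h\ell$. For large $j$ there are therefore $O_j(e^{\ell/16})$ records.

Fix a record, and fix $\mu_0$ among finitely many orbit representatives. At most $h$ curves are active at $0$ or $r$. So by Lemmas~\ref{lem:size} and \ref{lem:assemble} and by \eqref{eq:budget}, the number of possible $\mu_r$ is at most
\[\exp\big((hr-2A)+A+O(k\tau+u)\big)\le\exp\big(h\ell-\theta+O(\ell/j+2^j+u)\big).\]
The implied constants here do not depend on $j$. Fix $j$ so large that the term $O(\ell/j)$ is at most $\ell/16$.
\end{proof}

From now on, the \emph{thin time} of an interval is the time it spends outside $\T_{\epsilon_1}$.

\subsection{Progress in curve complexes}
The next proof follows the induction used by Rafi and Schleimer to bound antichains \cite[Lemma 5.1]{RSc}.

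\begin{lemma}\label{lem:progress}
Define active intervals using any fixed small $\epsilon$. For each $K$ there are $K'$ and $n_0$ as follows. Let $Y$ be nonannular and let $s_0<\dots<s_n$ satisfy $d_Y(s_0,s_n)\le K$. Suppose that no step $[s_{j-1},s_j]$ lies in the active interval of a curve essential in $Y$, and that for each step there is $V_j\sqsubset Y$ with $d_{V_j}(s_{j-1},s_j)\ge K'$. Then $n\le n_0$.
\end{lemma}
\begin{proof}
We may assume $K\ge M_\epsilon$. Suppose that $W\sqsubset Y$ is nonannular and $d_W(s_a,s_b)\le K$. If $a<j\le b$ and $V_j\sqsubset W$, then $d_{V_j}(s_a,s_b)\ge K'-O(1)$ by \eqref{eq:noback}. For large $K'$ it follows that $V_j\ne W$, and that some vertex $c$ of a fixed geodesic from $\pi_W(\mu_{s_a})$ to $\pi_W(\mu_{s_b})$ fails to cut $V_j$. So $V_j$ is the annulus about $c$ or is nested in a component of $W\setminus c$. Thus each of these $V_j$ is nested in one of at most $3(K+1)$ proper subdomains of $W$.

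Let $n(W)$ be the number of $j$ with $V_j\sqsubset W$. If $W$ is properly nested in $Y$, then some curve of $\partial W$ is essential in $Y$, so $I_W$ meets at most two steps. The other steps form at most two intervals, across each of which $d_W\le M_\epsilon$. Hence $n(W)\le2$ if $W$ is an annulus, and otherwise $n(W)\le2+6(K+1)\max n(W')$, where $W'$ ranges over proper subdomains of $W$. Induction on complexity bounds $n(W)$. The first paragraph with $W=Y$ then bounds $n$.
\end{proof}

\begin{corollary}\label{cor:progress}
Fix $K$.
\begin{enumerate}
\item A piece $([s,t],Y)$ with $d_Y(s,t)\le K$ has size $O(\tau)$.
\item A segment with $d_S(0,r)\le K$ spends time $O(1)$ in $\T_{\epsilon_1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Put $s_0=s$. Let $s_j$ be the first of the times $s_{j-1}+\tau,s_{j-1}+2\tau,\dots$ in $[s,t]$ for which $d_V(s_{j-1},s_j)\ge K'$ for some $V\sqsubset Y$, and stop when there is none. The active interval of a curve essential in $Y$ meets $[s,t]$ in length less than $\tau$, so Lemma~\ref{lem:progress} bounds the number of steps. Each step, and the remainder at the end, consists of an interval across which all projections to domains in $Y$ are bounded, followed by an interval of length at most $\tau$. It has size $O(\tau)$ by Theorem~\ref{thm:dist} and Lemma~\ref{lem:size}.

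(2) Use active intervals for some $\epsilon<\epsilon_1$. None of them contains a time at which $G$ is in $\T_{\epsilon_1}$. By Theorem~\ref{thm:dist}, two such times that are far enough apart have distance at least $K'$ in some domain. Lemma~\ref{lem:progress} and \eqref{eq:noback} bound the number of such times that are pairwise that far apart.
\end{proof}

Call a piece \emph{small} if its size is at most $C\tau$. Call two pieces $([s,t],Y)$ and $([s',t'],Y')$ \emph{twins} if some orientation-preserving homeomorphism $f\colon Y\to Y'$ satisfies
\[\rho\big(f(\mu_s|_Y),\mu_{t'}|_{Y'}\big)\le C\tau\quad\text{and}\quad\rho\big(f(\mu_t|_Y),\mu_{s'}|_{Y'}\big)\le C\tau.\]
Here $C$ is an implied constant in the sense of \S\ref{sec:background}. By \eqref{eq:ball}, small pieces have $e^{O(\tau)}$ shapes, and the shape of a piece leaves $e^{O(\tau)}$ possibilities for the shape of a twin.

\begin{lemma}\label{lem:twins}
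Fix $K$. Let $([s,t],Y)$ and $([s',t'],Y')$ be pieces. Suppose that $f\in\Mod(S)$ takes $Y$ to $Y'$, with $d_{Y'}(f\mu_s,\mu_{t'})\le K$ and $d_{Y'}(f\mu_t,\mu_{s'})\le K$. Then the pieces are both small or are twins.
\end{lemma}
\begin{proof}
By hyperbolicity and \eqref{eq:noback}, for each $a\in[s,t]$ there is $a'\in[s',t']$ with $d_{Y'}(f\mu_a,\mu_{a'})\le K_1$, where $K_1\ge K$ depends only on $K$. Let $K_2$ be much larger than $K_1$. If $d_Y(s,t)\le K_2$, then both pieces are small by Corollary~\ref{cor:progress}.

Otherwise choose $a$ with $d_Y(s,a)=K_2+O(1)$. Take a geodesic in $\cc(Y')$ from $f\mu_s$ to $\mu_{t'}$, and another from $f\mu_a$ to $\mu_{a'}$. They are far apart, so any proper subdomain $V$ of $Y'$ is cut by all the vertices of one of them. By bounded geodesic image,
\[d_V(f\mu_s,\mu_{t'})\le d_V(f\mu_s,f\mu_a)+d_V(\mu_{a'},\mu_{t'})+O(1).\]
This holds for $V=Y'$ as well. The parts of the two pieces over $[s,a]$ and $[a',t']$ have size $O(\tau)$ by Corollary~\ref{cor:progress}. So \eqref{eq:subadd} gives the first inequality in the definition of twins. The second is symmetric.
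\end{proof}

\section{Pairing the cells}\label{sec:pairing}

\subsection{Anchors}
\begin{definition}
An orbit $\mathcal O$ of domains under $\langle\phi\rangle$ is \emph{$P$--anchored} if there are points $o_V\in\cc(V)$, for $V\in\mathcal O$, such that
\begin{enumerate}
\item[(a)] $d_{\phi V}(\phi o_V,o_{\phi V})\le P$ for all $V\in\mathcal O$, and
\item[(b)] for each marking $\mu$, at most $P$ domains $V\in\mathcal O$ have $d_V(o_V,\mu)>P$.
\end{enumerate}
\end{definition}

The following lemma is a variant of the control on backtracking in \cite[\S12]{DM}.

\begin{lemma}\label{lem:anchor}
\begin{enumerate}
\item There is $P=P(S)$ such that, for every reducible $\phi$, every orbit of nonannular domains not nested in pseudo-Anosov components is $P$--anchored.
\item For each $\psi$ there is $P$ such that, for every conjugate $\phi$ of $\psi$, every orbit of domains, annular or not, is $P$--anchored.
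\end{enumerate}
\end{lemma}
\begin{proof}
We first choose points satisfying (a). In case (1), take $o_V\in\pi_V(\sigma(\phi))$ if this set is nonempty. Otherwise $V$ is nested in a component on which $\phi^N$ is the identity. The first return map then has finite order on $\cc(V)$, so by hyperbolicity it moves some point a distance $O(1)$. Carry this point around the orbit by $\phi$. In case (2) we may assume that $\phi=\psi$ is fixed. Fix a marking $\nu$ and take $o_V\in\pi_V(\nu)$. This satisfies (a) because $\sup_Vd_V(\nu,\psi\nu)$ is finite. In both cases $d_V(o_V,\sigma(\phi))=O(1)$ whenever $\sigma(\phi)$ cuts $V$.

We now prove (b). If $\partial V$ cuts no moving domain, then the orbit of $V$ has bounded size. Otherwise there is a moving domain $\Sigma$ such that either $V\pitchfork\Sigma$ or $V$ is properly nested in $\Sigma$. Put $f=\phi^N$ and $V_i=f^iV$. It suffices to bound the number of $i$ for which $d_{V_i}(o_{V_i},\mu)$ is large.

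Suppose that $V\pitchfork\Sigma$. For such $i$ the distance $d_{V_i}(\partial\Sigma,\mu)$ is large, so $d_\Sigma(f^i\partial V,\mu)=O(1)$ by Theorem~\ref{thm:MM}(3). The translation length of $f$ on $\cc(\Sigma)$ is bounded below, so there are boundedly many such $i$.

The nested case occurs only in (2). The Teichm\"uller axis of the fixed pseudo-Anosov map $f|_\Sigma$ lies in a thick part, so $d_W(\nu,f^n\nu)=O(1)$ for all $n$ and all proper subdomains $W$ of $\Sigma$. Choose $p_0\in\pi_\Sigma(\nu)$. The points $p_n=f^np_0$ form a quasigeodesic; let $p_n$ be nearest to $\pi_\Sigma(\mu)$. If $d_{V_i}(\nu,\mu)$ is large, then so is $d_{V_i}(f^n\nu,\mu)$, and hence $\partial V_i$ lies within $O(1)$ of a geodesic from $p_n$ to $\pi_\Sigma(\mu)$. So $p_n$ realizes the distance from $\partial V_i$ to the quasigeodesic up to $O(1)$. Applying $f^{-i}$, we see that $p_{n-i}$ does the same for $\partial V$. By hyperbolicity this holds for boundedly many $i$.
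\end{proof}

\subsection{Heights}\label{sec:heights}
A \emph{$D$--segment for $\phi$} is a segment with $d(G(0),x_0)\le D$ and $d(G(r),\phi x_0)\le D$. In the rest of this section $P$ and $D$ are fixed, and $G$ is a $D$--segment for $\phi$ with $r>0$. Note that $d_V(\phi\mu_0,\mu_r)=O(1)$ for all $V$.

Let $\mathcal O$ be a $P$--anchored orbit of nonannular domains. For $Y\in\mathcal O$ let $\omega_Y\colon[0,a_Y]\to\cc(Y)$ be a geodesic from $o_Y$ to $\pi_Y(\mu_0)$. After moving the anchors by at most $P$, we may assume that $a_Y>0$ for at most $P$ domains.

The geodesic $\omega_Y'=\phi\circ\omega_{\phi\inv Y}$ runs from near $o_Y$ to near $\pi_Y(\mu_r)$. By hyperbolicity there is $b_Y\in[0,\min\{a_Y,a_{\phi\inv Y}\}]$ such that
\begin{equation}\label{eq:shared}
d_Y(\omega_Y(v),\omega_Y'(v))=O(1)\quad\text{for }v\le b_Y,
\end{equation}
and such that the remaining parts of $\omega_Y$ and $\omega'_Y$ together lie at bounded Hausdorff distance from a geodesic joining $\pi_Y(\mu_0)$ to $\pi_Y(\mu_r)$. By \eqref{eq:noback}, the point $\pi_Y(\mu_s)$ moves monotonically along that geodesic up to bounded error.

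Hence there are a time $m_Y$ and a continuous \emph{height} function $H_Y$ on $[0,r]$ with the following properties. It decreases weakly from $a_Y$ to $b_Y$ on $[0,m_Y]$, it increases weakly from $b_Y$ to $a_{\phi\inv Y}$ on $[m_Y,r]$, and
\begin{equation}\label{eq:height}
\pi_Y(\mu_s)\text{ is within $O(1)$ of }
\begin{cases}\omega_Y(H_Y(s))&\text{if }s\le m_Y,\\ \omega_Y'(H_Y(s))&\text{if }s\ge m_Y.\end{cases}
\end{equation}
In particular $H_Y(s)=d_Y(o_Y,\mu_s)+O(1)$.

\subsection{The pairing}
\begin{proposition}\label{prop:pair}
Choose any scale and any family of $P$--anchored orbits. The cells whose domains lie in these orbits can be subdivided into $O(k)$ pieces, some of which are small and the rest of which are partitioned into pairs of twins.
\end{proposition}
\begin{proof}
Consider only the $O(k)$ orbits that contain the domain of a cell. The \emph{critical values} of such an orbit $\mathcal O$ are the numbers $a_Y$ and $b_Y$ for $Y\in\mathcal O$, and the numbers $H_Y(s)$ where $Y\in\mathcal O$ and $s\in I_Y$ is a cut time. Any time lies in $O(1)$ of the intervals $I_Y$. So all the orbits together have $O(k)$ critical values.

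Let $K$ be a large constant. For consecutive critical values $v<v'$ of $\mathcal O$ with $v'-v>3K$, call $B=[v+K,v'-K]$ a \emph{band}. If $b_Y<B<a_Y$, then $H_Y\inv(B)\cap[0,m_Y]$ is a \emph{descent} in $Y$. If $b_Y<B<a_{\phi\inv Y}$, then $H_Y\inv(B)\cap[m_Y,r]$ is an \emph{ascent} in $Y$.

\emph{Each ascent or descent $[s,t]$ in $Y$ is a piece.} At a time outside $I_Y$ the height is within $O(1)$ of one of the critical values $H_Y(0)$ and $H_Y(r)$. Hence $[s,t]\subset I_Y$. It follows that $[s,t]$ contains no cut time, and so lies in a slice $J$. Since $C_J$ is in the base of both $\mu_s$ and $\mu_t$, and $d_Y(s,t)\ge K-O(1)$, no curve of $C_J$ cuts $Y$. This proves the claim. If moreover $t-s\ge\tau$, then $\partial Y\subset C_J$ and so $(J,Y)$ is a cell.

\emph{Descents are matched with ascents.} Given a descent through $B$ in $Y$, let $j\ge1$ be least with $b_{\phi^jY}<B$. For $0<i<j$ we have $b_{\phi^iY}>B$. So the domains $Y,\phi Y,\dots,\phi^{j-1}Y$ are distinct and satisfy $a_{\phi^iY}>B$. Therefore $j$ exists, $j\le P$, and there is an ascent through $B$ in $Y'=\phi^jY$. The same procedure with $\phi\inv$ recovers the descent from the ascent, so this is a bijection.

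For $v\in B$, applying \eqref{eq:shared} in the $j-1$ intermediate domains shows that $\phi^j\omega_Y(v)$ is within $O(1)$ of $\omega'_{Y'}(v)$. By \eqref{eq:height}, Lemma~\ref{lem:twins} applies to the matched pieces with $f=\phi^j$. They are both small or are twins. If one has duration less than $\tau$, then it is small by Lemma~\ref{lem:size}, and hence both are small. Otherwise both lie in cells.

\emph{Subdivision.} Suppose that $H_Y$ is not identically zero, which holds for at most $2P$ domains in each orbit. Cut the cells with domain $Y$ at $m_Y$ and at the endpoints of the ascents and descents in $Y$. On each side of $m_Y$, also cut at one preimage of each critical value attained on that side. This makes $O(k)$ cuts in all. On any resulting piece that is not an ascent or a descent, $H_Y$ is monotone and varies by at most $3K$. Such a piece is small by \eqref{eq:height} and Corollary~\ref{cor:progress}. So is any cell with $H_Y\equiv0$.
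\end{proof}

Twists cannot be paired in this way, but they satisfy linear relations.

\begin{lemma}\label{lem:twists}
Suppose that all orbits of annuli are $P$--anchored. Then the persistent curves can be partitioned into groups of at most $2P$ curves, in each of which $|\sum t_c|\le e^{O(\tau)}$.
\end{lemma}
\begin{proof}
Put $n_c=\tw_c(o_c,\mu_0)$ if $d_c(o_c,\mu_0)>P$, and $n_c=0$ otherwise. Then
\[t_c=\tw_c(o_c,\phi\mu_0)-\tw_c(o_c,\mu_0)+O(1)=n_{\phi\inv c}-n_c+O(1).\]
In a given orbit, let $E$ be the set of $c$ with $n_c\ne0$ or $n_{\phi\inv c}\ne0$. Then $|E|\le2P$ and $\sum_{c\in E}t_c=O(1)$, while $t_c=O(1)$ for the other curves in the orbit. A curve that is not persistent has $|t_c|\lesssim e^\tau$ by Lemma~\ref{lem:size}. Let the persistent curves of $E$ form one group, and let each other persistent curve form a group by itself.
\end{proof}

\section{Counting with cells}\label{sec:counting}

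Call a $D$--segment of length $r$ \emph{half-thin} if its thin time is at least $r/2-D$.

\begin{theorem}\label{thm:gap}
\begin{enumerate}
\item For each $\psi$ there is $\eta>0$ such that, for each fixed $D$, only $O(e^{(h/2-\eta)n})$ conjugates of $\psi$ have a half-thin $D$--segment with length in $[n,n+1)$.
\item All but $e^{(h-2+o(1))R}$ of the elements $\phi\in\Lambda_\red(x_0,x_0,R)$ are principal and have $|\gamma_\phi|\le e^{R/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For each element $\phi$ to be counted take a segment $G$: the given one in (1), and the segment from $x_0$ to $\phi x_0$ in (2). In both cases we count those with length $r\in[n,n+1)$, where $n$ is large. By \eqref{eq:scale}, some power of two $\tau\in[n^{1/4},n^{1/2}]$ satisfies
\[k\tau=O(n/\log n),\qquad\text{and so}\qquad k=O(n^{3/4}).\]
In case (2), call a cell or piece \emph{free} if its domain is nested in a pseudo-Anosov component of $\phi$. In case (1) nothing is free. Subdivide the other cells by Lemma~\ref{lem:anchor} and Proposition~\ref{prop:pair}.

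Record the following data, in the order used in Lemma~\ref{lem:assemble}.
\begin{itemize}
\item The scale $\tau$.
\item For each piece, its topological type, the integer parts of its duration and thin time, and whether it is free, small or paired. If it is paired, record the index of its twin.
\item For each persistent curve, the integer part of $|I_c|$ and, in case (1), the index of its group in Lemma~\ref{lem:twists}.
\end{itemize}
There are $n^{O(k)}=e^{o(n)}$ records. Fix one. Each of the sums below is determined by the record up to $O(k)$. There are $O(1)$ possibilities for $\mu_0$, and $\mu_r$ determines $\phi$ up to $O(1)$ possibilities. So by Lemma~\ref{lem:assemble} it suffices to count the lists of shapes and twists.

Define the \emph{cost} of a piece with domain $Y$, duration $\ell$ and thin time $\theta$ to be $h_Y\ell$ if $Y\ne S$, and $\min\{h\ell,(h+\frac18)\ell-\theta\}$ if $Y=S$. Costs are nonnegative. By Lemma~\ref{lem:size} and Proposition~\ref{prop:thin}, with $u=O(\tau)$, a piece has at most $\exp(\text{cost}+O(\tau))$ possible shapes. In a pair of twins we need only pay for the cheaper one, and we need not pay for small pieces. Let $U$ be the total cost of all pieces and $U_0$ that of the free ones. Then there are at most
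\begin{equation}\label{eq:shapes}
\exp\big(\tfrac12U+\tfrac12U_0+o(n)\big)
\end{equation}
lists of shapes, and $U\le hr-2A$ by \eqref{eq:budget}.

\emph{Case (1).} Here $U_0=0$. In each group, the twist about the curve with the longest active interval is determined by the others up to $e^{O(\tau)}$ possibilities. By Lemma~\ref{lem:size}, there are thus at most $\exp(A-\frac{A}{2P}+o(n))$ lists of twists. If $A\ge r/4$, the total count is at most $\exp(\frac h2r-\frac{r}{8P}+o(n))$.

If $A<r/4$, the pieces with domain $S$ cover all but length $r/4$ of $[0,r]$. Their total thin time is then at least $r/4-D$, so $U\le hr-2A-r/8+D$. The total count is at most $\exp(\frac h2r-\frac r{16}+o(n))$. Taking $P\ge1$, we obtain (1) with $\eta=1/(20P)$.

\emph{Case (2).} There are at most $e^{A+o(n)}$ lists of twists. By \eqref{eq:shapes} the total count is at most $\exp(\frac h2r+\frac12U_0+o(n))$.

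Suppose that the free cells $(J,Y)$ of some slice satisfy $\sum h_Y>h-4$. Pants decompositions of their domains then contain at least $\xi(S)-1$ curves in all. These curves are disjoint and distinct from the curves of $\sigma(\phi)\cup\bigcup\partial Y$, so the latter multicurve is a single curve. It follows that $\phi$ is principal and $J\subset I_{\gamma_\phi}$. Hence $U_0\le(h-4)r$ if $\phi$ is not principal, and $U_0\le(h-4)r+2|I_{\gamma_\phi}|$ if it is.

In the principal case $|\gamma_\phi|_{x_0}=|\gamma_\phi|_{\phi x_0}$. So \eqref{eq:ker} gives $|\gamma_\phi|\lesssim\min\{e^s,e^{r-s}\}$ for all $s\in I_{\gamma_\phi}$. If $|\gamma_\phi|>e^{R/2}$, this forces $|I_{\gamma_\phi}|=O(1)$. Thus all the exceptional elements have $U_0\le(h-4)r+O(1)$, and there are at most $e^{(h-2)n+o(n)}$ of them. Now sum over $n\le R$.
\end{proof}

\section{Finding short conjugators}\label{sec:conjugators}

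In this section $\psi$ is fixed. The next proof is an instance of the thinness of Teichm\"uller triangles along thick subsegments; compare \cite[Theorem 8.1]{R2} and \cite{DDM}.

\begin{proposition}\label{prop:reduce}
There is $D$ such that every conjugate $\phi$ of $\psi$ can be written as $f\phi'f\inv$, where $\phi'$ has a half-thin $D$--segment whose length $r'$ satisfies
\[2d(x_0,fx_0)+r'\le d(x_0,\phi x_0)+D.\]
\end{proposition}
\begin{proof}
Let $G\colon[0,r]\to\T(S)$ join $x_0$ to $\phi x_0$. We may assume $r>0$. Apply \S\ref{sec:heights} to the orbit $\{S\}$, and write $H=H_S$ and $m=m_S$. By \eqref{eq:height} there is a constant $K$ such that:
\begin{itemize}
\item $d_S(\phi\mu_s,\mu_t)\le K$ if $s\le m\le t$ and $H(s)=H(t)$;
\item $d_S(s,t)$ is within $K$ of $|H(s)-H(t)|$ if $s,t$ lie on the same side of $m$.
\end{itemize}
We take $K$ larger than $3$ and than the diameter in $\cc(S)$ of any marking.

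A \emph{window} is an interval of length $\ell$, lying on one side of $m$, with thin time at most $\ell/2$. By Corollary~\ref{cor:progress}(2), we can fix $\ell$ so that the image under $H$ of every window contains $[w-100K,w+100K]$ for some integer $w$. If there is no window, then $G$ has thin time at least $r/2-\ell$ and we take $f=1$.

Otherwise choose a window for which $w$ is as small as possible. We assume that it lies in $[0,m]$; the other case is symmetric. For each height $v$ with $|v-w|\le100K$, choose times $s(v)$ in the window and $t(v)\ge m$ with that height. Put $s=s(w)$ and $t=t(w)$. By minimality of $w$ there is no window in $[s,t]$, so $G|_{[s,t]}$ has thin time at least $(t-s)/2-\ell$. We will show that
\begin{equation}\label{eq:close}
d(\phi G(s),G(t))=O(1).
\end{equation}
The window is uniformly thick by Wolpert's lemma, so its markings are within bounded $\rho$--distance of one another. Put $\nu=\phi\mu_s$.

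First we claim that $\rho(\nu,\mu_{t(v)})=O(1)$ when $|v-w|\le20K$. We have $d_S(\nu,\mu_{t(v)})\le22K$. Let $V$ be a proper domain. If $\partial V$ is more than $25K$ from $\nu$ in $\cc(S)$, then bounded geodesic image bounds $d_V(\nu,\mu_{t(v)})$. If not, the same theorem bounds $d_V(\phi\mu_{s(v')},\mu_{t(v')})$ for $v'=w\pm100K$. Both markings $\mu_{t(w\pm100K)}$ then project near $\nu$ in $\cc(V)$, and by \eqref{eq:noback} so does $\mu_{t(v)}$. The claim follows from Theorem~\ref{thm:dist}.

Next we show that $G(t)$ is uniformly thick. For $j=-1,0,1,2$ let $t_j=t(w+10jK)$, and let $\beta_j$ be a base curve of $\mu_{t_j}$. Consecutive curves $\beta_j$ fill $S$, and all have bounded intersection with $\nu$. Up to homeomorphism there are finitely many such configurations, so $i(\nu,\cdot)\lesssim i(\beta_j,\cdot)+i(\beta_{j+1},\cdot)$. By \eqref{eq:int}, we get $i(\nu,\mu_0)\lesssim e^{t_0}$ and $i(\nu,\mu_r)\lesssim e^{r-t_1}$. Hence
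\[r\le\rho(\mu_0,\nu)+\rho(\nu,\mu_r)+O(1)\le t_0+r-t_1+O(1),\]
so $t_1-t_0=O(1)$. No curve is active at both $t_0$ and $t_1$, because $d_S(t_0,t_1)\ge9K$. By Wolpert's lemma $G(t)=G(t_0)$ is uniformly thick. Theorem~\ref{thm:dist} now gives \eqref{eq:close}.

It follows from \eqref{eq:close} that $r-t=s+O(1)$. Since $G(s)$ is uniformly thick, some $f$ satisfies $d(fx_0,G(s))=O(1)$. Then $f\inv G|_{[s,t]}$ is the required segment for $\phi'=f\inv\phi f$.
\end{proof}

\begin{corollary}\label{cor:tight}
Fix $x,y$. Then $|\Lambda_\psi(x,y,R)|\lesssim e^{hR/2}$. Moreover, for each $\varepsilon>0$ there is $K$ such that all but $\varepsilon e^{hR/2}$ of the elements of $\Lambda_\psi(x,y,R)$ have the form $f\psi f\inv$ with $d(x_0,fx_0)\le R/2+K$.
\end{corollary}
\begin{proof}
By the triangle inequality we may assume $x=y=x_0$. By \eqref{eq:ball} and Theorem~\ref{thm:gap}(1), the number of elements for which Proposition~\ref{prop:reduce} gives $r'\ge n_0$ is at most a constant times
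\[\sum_{n\ge n_0}e^{h(R-n)/2}\,e^{(h/2-\eta)n}\lesssim e^{-\eta n_0}e^{hR/2}.\]
Taking $n_0=0$ gives the first claim. For the second, take $n_0$ large. There are finitely many $\phi'$ with $r'<n_0$, and for each of them we fix an element conjugating $\psi$ to $\phi'$.
\end{proof}

\section{Equidistribution of mapping classes}\label{sec:equi}

The result of this section is a convenient form of known equidistribution statements. It is close to the bisector count of \cite{ABEM} and to \cite{AH}. The use of currents to count lattice points goes back to Rafi and Souto \cite{RSo}.

Let $Y$ be a surface with $\xi(Y)\ge1$ and a basepoint $x_0\in\T(Y)$. Let $\E=\E(Y)$ be the closure of $\{tf\mid t>0,\ f\in\Mod(Y)\}$ in the space of continuous self-maps of $\ML(Y)$, under locally uniform convergence. It is closed under composition, which is continuous. Put
\[\|F\|_{x,y}=\max_{|a|_x=1}|Fa|_y,\qquad\|F\|=\|F\|_{x_0,x_0}.\]
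These functions are continuous, and $\|f\|_{x,y}=e^{d(fx,y)}$ for $f\in\Mod(Y)$ by \eqref{eq:ker}.

Choose finitely many curves $c_j$ such that $a\mapsto(i(a,c_j))_j$ is a proper embedding of $\ML(Y)$, and put $\mathbf c=\sum c_j$. Suppose that the numbers $\|t_nf_n\|=\|t_nf_n\inv\|$ are bounded. Along a subsequence all the laminations $t_nf_n^{\pm1}c_j$ converge. Since $i(t_nf_n^{\pm1}a,c_j)=i(a,t_nf_n^{\mp1}c_j)$, both sequences of maps $t_nf_n^{\pm1}$ converge. So the sets $\{\|F\|\le K\}$ are compact. Also, $\E$ has a continuous norm-preserving involution $F\mapsto F^*$, characterized by $i(Fa,b)=i(a,F^*b)$, with $(tf)^*=tf\inv$.

Write $\lambda\otimes\zeta$ for the map $a\mapsto i(\zeta,a)\lambda$. Let $\mathcal P=\{\zeta\mid i(\zeta,\mathbf c)=1\}$, with the measure $\bar\mm(B)=\mm((0,1]\cdot B)$.

\begin{proposition}\label{prop:equi}
Let $\Gamma$ be $\Mod(Y)$ or $\PMod(Y)$. There is $\kappa>0$ such that the measures $\nn_T=T^{-h_Y}\sum_{f\in\Gamma}\delta_{f/T}$ converge vaguely on $\E$, as $T\to\infty$, to the image $\nn$ of $\kappa\,\mm\times\bar\mm$ under $(\lambda,\zeta)\mapsto\lambda\otimes\zeta$. The measure $\nn$ is invariant under composition with $\Gamma$ on either side.
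\end{proposition}
\begin{proof}
The measures $\nn_T$ are locally bounded by \eqref{eq:ball}. Let $\nn$ be a subsequential limit. Like $\nn_T$, it is invariant under $F\mapsto F^*$ and under $\Gamma$ on either side. The map taking $F$ to the current $F\mathbf c=\sum Fc_j$ is continuous, and it is proper because $i(F\mathbf c,\mathbf c)\asymp\|F\|$. By Theorem~\ref{thm:ES} it pushes $\nn$ forward to $\kappa_0\mm$, where $\kappa_0>0$ does not depend on the subsequence.

So for $\nn$--almost every $F$, the current $\lambda=F\mathbf c$ is a generic lamination. Since $i(fa/T,fb/T)=i(a,b)/T^2$, every $F$ in the support of $\nn$ satisfies $i(Fa,Fb)=0$ for all $a,b$. Hence $i(Fa,\lambda)=0$, and so $Fa=u(a)\lambda$ for some number $u(a)$. Choosing $b$ with $i(\lambda,b)=1$ gives $u(a)=i(a,F^*b)$. Thus $F=\lambda\otimes\zeta$ with $\zeta\in\mathcal P$, and we may regard $\nn$ as a measure on $\ML(Y)\times\mathcal P$.

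For Borel $B\subset\mathcal P$, the measure $\nn(\,\cdot\times B)\le\kappa_0\mm$ is $\Gamma$--invariant. By ergodicity it is a multiple of $\mm$. So $\nn=\mm\times\mathbf p$ for some measure $\mathbf p$. Finally, $F^*\mathbf c=i(\lambda,\mathbf c)\zeta$ also has distribution $\kappa_0\mm$. Evaluating on $(0,1]\cdot B$ gives $\bar\mm(\mathcal P)\,\mathbf p(B)=\kappa_0\bar\mm(B)$, which determines $\mathbf p$.
\end{proof}

\section{Counting in curve stabilizers}\label{sec:stab}

\subsection{A single curve}
\begin{proposition}\label{prop:single}
For every curve $\gamma$ and all $x,y$, the limit $c_\gamma(x,y)$ in Theorem~\ref{thm:red} exists and lies in $(0,\infty)$.
\end{proposition}
\begin{proof}
Let $Y_j$ be the one or two components of $S\setminus\gamma$ that are not pairs of pants, so that $\sum h_{Y_j}=h-2$. Let $\Gamma\le\Stab(\gamma)$ be the finite-index subgroup fixing each puncture and each side of $\gamma$. Restriction $\phi\mapsto(\phi|_{Y_j})_j$ maps $\Gamma$ onto $\prod\PMod(Y_j)$, and the kernel is generated by the Dehn twist about $\gamma$. It suffices to count $\Gamma$, since counting a coset $\Gamma f$ amounts to replacing $x$ by $fx$.

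Use Dehn--Thurston coordinates for a pants decomposition containing $\gamma$. Fix a curve $b_0$ crossing $\gamma$ and put $q(\phi)=q_\gamma(\phi b_0)/i(b_0,\gamma)$. On each fiber of the restriction map, $q$ is a bijection onto a coset of $\Z$. For $L=e^R$ put
\[p_L(\phi)=\big((\phi|_{Y_j}/L)_j,\ q(\phi)/L\big)\in\textstyle\prod_j\E(Y_j)\times\R.\]
By Proposition~\ref{prop:equi}, the measures $L^{-(h-1)}\sum_{\phi\in\Gamma}\delta_{p_L(\phi)}$ converge vaguely to the product $\nn_\gamma$ of the limit measures for the $Y_j$ and Lebesgue measure. If $\|\phi\|_{x,y}\le L$, then $i(\phi a,b)=O(L)$ for any fixed curves $a,b$. So $p_L(\phi)$ then lies in a fixed compact set.

Suppose that $L_n\to\infty$ and $p_{L_n}(\phi_n)\to p=((\lambda_j\otimes\zeta_j)_j,t)$. We claim that $\phi_n/L_n$ converges in $\E(S)$ to the map
\[F_p\colon b\longmapsto\textstyle\sum_ji(\zeta_j,b)\,\lambda_j+|t|\,i(\gamma,b)\,\gamma.\]
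Fix a curve $b$ crossing $\gamma$. Then $i(\phi_nb,\gamma)/L_n\to0$. For every curve $c$ in $Y_j$,
\[i(\phi_nb,c)/L_n=i(b,\phi_n\inv c)/L_n\to i(b,\zeta_j)\,i(\lambda_j,c).\]
Since $d_\gamma(\phi_nb,\phi_nb_0)$ is bounded, \eqref{eq:DT} gives $q_\gamma(\phi_nb)/L_n\to t\,i(b,\gamma)$. So the coordinates of $\phi_nb/L_n$ are bounded, and its only possible limit is $F_pb$. Finitely many such curves $b$ fill $S$, so $\|\phi_n/L_n\|$ is bounded. Multiples of such curves are dense in $\ML(S)$, so the claim follows by compactness.

The function $p\mapsto\|F_p\|_{x,y}$ is homogeneous of degree $1$, and $\nn_\gamma$ is a nonzero locally finite measure, homogeneous of degree $h-1$. So the set where this function equals $1$ is null, and the set where it is at most $1$ has positive measure. By the claim and the portmanteau theorem,
\[L^{-(h-1)}\#\{\phi\in\Gamma\mid\|\phi\|_{x,y}\le L\}\longrightarrow\nn_\gamma\{p\mid\|F_p\|_{x,y}\le1\}.\]
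The limit is finite because the points counted lie in a fixed compact set.
\end{proof}

\subsection{Summing over curves}
\begin{proposition}\label{prop:tail}
For $1\le\ell\le\sqrt L$, there are $O(L^{h-1}/\ell)$ pairs $(\gamma,\phi)$ with $\ell/2<|\gamma|\le\ell$, $\phi\gamma=\gamma$ and $\|\phi\|\le L$.
\end{proposition}
\begin{proof}
We encode each pair by a single curve and then count those curves.

\emph{Encoding.} Fix a marking $\nu$, and fix three curves at pairwise distance at least $10$ in $\cc(S)$. Any two of them fill. So for each $\gamma$, at least two of them have intersection number $\asymp|\gamma|$ with $\gamma$. Call these $\alpha$ and $\beta$, named so that $d_S(\beta,\gamma)\le d_S(\alpha,\gamma)$. It suffices to count the pairs for which $\gamma$ lies in the set $\mathcal X$ of curves that give a fixed $(\alpha,\beta)$ and belong to the orbit of a fixed curve $\gamma_0$.

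Let $\gamma\in\mathcal X$. Every vertex of a geodesic from $\beta$ to $\gamma$ is at least as far from $\alpha$ as from $\beta$, and so is at distance at least $5$ from $\alpha$. Hence $\alpha$ and $\gamma$ fill, and $d_V(\beta,\gamma)=O(1)$ for all domains $V$ that $\alpha$ does not cut. Suppose that $z\in\Mod(S)$ fixes $\alpha$ and takes some curve of $\mathcal X$ into $\mathcal X$. Then $d_V(\beta,z\beta)=O(1)$ for those $V$. Since $z\alpha=\alpha$, it follows that $d_V(\nu,z\nu)=O(1)$ for all $V$. So $z$ lies in a fixed finite set.

For each $\gamma\in\mathcal X$ choose $f_\gamma$ with $f_\gamma\gamma=\gamma_0$. The curve $a=f_\gamma\alpha$ meets $S\setminus\gamma_0$ in a filling system of arcs. After identifying parallel arcs, there are finitely many such systems up to $\Stab(\gamma_0)$. We may therefore choose $f_\gamma$ so that the system belongs to a fixed finite list. By twisting, we may also arrange that $d_{\gamma_0}(a,\nu)=O(1)$.

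Assign to $(\gamma,\phi)$ the curve $b=f_\gamma\phi\alpha$. If $(\gamma',\phi')$ gives the same curve, then $z=(f_{\gamma'}\phi')\inv f_\gamma\phi$ fixes $\alpha$ and takes $\gamma$ to $\gamma'$. Since $z$ and $(\gamma,\phi)$ determine $(\gamma',\phi')$, the assignment has fibers of bounded size.

\emph{Counting.} We have $i(a,b)=i(\alpha,\phi\alpha)\lesssim L$ and $i(a,\gamma_0)=i(b,\gamma_0)=n$, where $n\asymp\ell$. Realize $a$, $b$ and $\gamma_0$ as geodesics at $x_0$.

Each curve $c$ in $S\setminus\gamma_0$ is homotopic to a concatenation of arcs of $a$ and arcs of $\gamma_0$. The number of arcs needed depends only on $c$ and the arc system. Hence $i(b,c)\lesssim L$ for any fixed such $c$.

Since $\xi(S)\ge2$, some component $Y$ of $S\setminus\gamma_0$ is not a pair of pants. It contains at least $n/2$ arcs of $a$, so some parallel class contains $\gtrsim n$ of them. One of these meets $b$ only $O(L/n)$ times. Surgering this arc along $\partial Y$ gives a curve $c_0$ essential in $Y$, from a fixed finite list, with
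\[i(b,c_0)\lesssim L/n+n\lesssim L/\ell.\]

Each of $a$ and $b$ crosses a fixed collar of $\gamma_0$ in $n$ arcs. In the annular cover, the parts of a crossing geodesic outside the collar have bounded projection to the core. So each of these arcs of $a$ meets each of these arcs of $b$ at least $d_{\gamma_0}(a,b)-O(1)$ times. Thus $d_{\gamma_0}(a,b)\lesssim1+L/n^2$, and \eqref{eq:DT} gives $|q_{\gamma_0}(b)|\lesssim n+L/n\lesssim L/\ell$.

Now use Dehn--Thurston coordinates for a fixed pants decomposition containing $\gamma_0$ and $c_0$. The coordinates $i(b,\gamma_0)$, $q_{\gamma_0}(b)$ and $i(b,c_0)$ are $O(\ell)$, $O(L/\ell)$ and $O(L/\ell)$. The other $h-3$ coordinates are $O(L)$. So there are $O(L^{h-1}/\ell)$ possibilities for $b$.
\end{proof}

\section{The asymptotics}\label{sec:finish}

\subsection{Conjugacy classes}
Fix a non-central element $\psi$ and write $Z=Z(\psi)$. Call $\zeta\in\ML(S)$ \emph{good} if it is generic and $\psi\zeta$ is not a multiple of $\zeta$. In that case $i(\zeta,\psi\zeta)>0$.

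\begin{lemma}\label{lem:good}
Almost every lamination is good. Each good lamination has a neighborhood $\mathcal U$ such that, for every $K$, only finitely many $z\in Z$ satisfy $|z\zeta|\le K$ for some $\zeta\in\mathcal U$.
\end{lemma}
\begin{proof}
The map $\psi$ is piecewise linear and preserves $\mm$. So if its eigenvectors have positive measure, it is the identity on an open cone. Choose a finite set of curves that only central elements fix pointwise. A high power of a suitable pseudo-Anosov element moves all of them into the cone. Then a conjugate of $\psi$ is central, which is a contradiction.

If $\zeta$ is good, then $i(\zeta,a)+i(\psi\zeta,a)\gtrsim|a|$ for all $a\in\ML(S)$. By compactness this holds uniformly for $\zeta$ in a neighborhood $\mathcal U$. For $z\in Z$ and the curves $c_j$ of \S\ref{sec:equi}, we get
\[|z\inv c_j|\lesssim i(z\zeta,c_j)+i(\psi z\zeta,c_j)\lesssim|z\zeta|.\]
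Since the $c_j$ fill, a bound on $|z\zeta|$ leaves finitely many $z$.
\end{proof}

For good $\zeta$, put $w(\zeta)=1/n$ if the function $z\mapsto|z\zeta|$ on $Z$ has exactly $n$ minimizers and the identity is one of them. Put $w(\zeta)=0$ in all other cases. Then $w$ is Borel and scale invariant, and $\sum_{z\in Z}w(z\zeta)=1$ almost everywhere. The volume in Theorem~\ref{thm:conj} is, by definition,
\begin{equation}\label{eq:V}
V(\psi)=\int_{\{i(\zeta,\psi\zeta)\le1\}}w\,d\mm=\int_{\mathcal P}\frac{w(\zeta)}{i(\zeta,\psi\zeta)^{h/2}}\,d\bar\mm(\zeta)\ \in(0,\infty].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Put $T=e^{R/2}$, and let $\kappa$ and $\nn$ be given by Proposition~\ref{prop:equi} for $\Mod(S)$. The function $Q(F)=\|F\psi F^*\|_{x,y}$ is continuous on $\E(S)$ and satisfies $Q(Fz)=Q(F)$ for $z\in Z$. We have $f\psi f\inv\in\Lambda(x,y,R)$ if and only if $Q(f/T)\le1$. By \eqref{eq:ker},
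\begin{equation}\label{eq:Q}
Q(\lambda\otimes\zeta)=i(\zeta,\psi\zeta)\,|\lambda|_x\,|\lambda|_y.
\end{equation}
In particular $\nn\{Q=1\}=0$.

For $K\ge1$ define
\begin{gather*}
\chi_K(F)=\min\big\{1,\max\{0,K+1-\|F\|\}\big\},\qquad X_K(F)=\sum_{z\in Z}\chi_K(Fz),\\
W_K=\chi_K/\max\{1,X_K\}.
\end{gather*}
Then $W_K$ is bounded and has compact support. Wherever $X_K$ is finite, and in particular at the points $f/T$, we have $\sum_zW_K(Fz)=\min\{1,X_K(F)\}$.

We check that $W_K$ is continuous $\nn$--almost everywhere. Let $F_0=\lambda\otimes\zeta$ with $\zeta$ good and $\lambda\ne0$, and choose $b$ with $F_0^*b=\zeta$. For $F$ near $F_0$ the lamination $F^*b$ is near $\zeta$, and $\|Fz\|=\|z\inv F^*\|\ge|z\inv F^*b|/|b|$. By Lemma~\ref{lem:good}, the sum $X_K$ has only finitely many nonzero terms on a neighborhood of $F_0$. So $W_K$ is continuous at $F_0$.

Conjugates of $\psi$ correspond to cosets $fZ$. Put
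\[N_K(T)=\sum_{f\,:\,Q(f/T)\le1}W_K(f/T)=\sum_{fZ\,:\,Q(f/T)\le1}\min\{1,X_K(f/T)\}.\]
Each element of $\Lambda_\psi(x,y,R)$ contributes at most $1$ to this sum, and it contributes exactly $1$ if it has a conjugator with $\|f\|\le KT$. By Corollary~\ref{cor:tight}, there are numbers $\varepsilon_K\to0$ such that
\begin{equation}\label{eq:sandwich}
N_K(T)\le|\Lambda_\psi(x,y,R)|\le N_K(T)+\varepsilon_KT^h.
\end{equation}
By Proposition~\ref{prop:equi},
\[\lim_{T\to\infty}\frac{N_K(T)}{T^h}=\int_{\{Q\le1\}}W_K\,d\nn=\int_{\{Q\le1\}}w(\zeta)\min\{1,X_K(\lambda\otimes\zeta)\}\,d\nn.\]
For the second equality, insert $\sum_zw(z\zeta)=1$ and use the invariance of $\nn$ under $\lambda\otimes\zeta\mapsto(\lambda\otimes\zeta)z=\lambda\otimes z\inv\zeta$. As $K\to\infty$, the last integral increases to
\[\int_{\{Q\le1\}}w(\zeta)\,d\nn=\kappa\,\Theta(x,y)\,V(\psi),\]
by \eqref{eq:Q}, \eqref{eq:V} and the homogeneity of $\mm$. This quantity is finite because $N_K(T)\le|\Lambda_\psi(x,y,R)|\lesssim T^h$, with a constant independent of $K$. Since $\Theta(x,y)>0$, we get $V(\psi)<\infty$. The theorem now follows from \eqref{eq:sandwich}.
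\end{proof}

\subsection{Reducible and finite-order elements}
\begin{proof}[Proof of Theorem~\ref{thm:red}]
Fix $x,y$. Then $\Lambda(x,y,R)\subset\Lambda(x_0,x_0,R')$ with $R'=R+O(1)$. By Corollary~\ref{cor:tight} there are $O(e^{hR/2})$ finite-order elements in this set, which is $o(e^{(h-1)R})$ since $h\ge4$. By Theorem~\ref{thm:gap}(2), all but $o(e^{(h-1)R})$ of its reducible elements are principal with $|\gamma_\phi|\le e^{R'/2}$.

Hence, by Proposition~\ref{prop:single}, the number of principal $\phi\in\Lambda(x,y,R)$ with $\gamma_\phi=\gamma$ is asymptotic to $c_\gamma(x,y)e^{(h-1)R}$ for each $\gamma$. Summing Proposition~\ref{prop:tail} over dyadic ranges shows that only $O(e^{(h-1)R}/K)$ principal elements have $K<|\gamma_\phi|\le e^{R'/2}$, for any $K\ge1$. So every limit point of $e^{-(h-1)R}|\Lambda_\red(x,y,R)|$ lies between
\[\sum_{|\gamma|\le K}c_\gamma(x,y)\qquad\text{and}\qquad\sum_{|\gamma|\le K}c_\gamma(x,y)+O(1/K).\]
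These sums are finite. The upper bound for $K=1$ bounds all the partial sums, so the series converges. Now let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The reducible case is Theorem~\ref{thm:red}. There are finitely many conjugacy classes of finite-order elements, and the central ones contribute $O(1)$. So Theorem~\ref{thm:conj} gives the finite-order asymptotics with
\[C_\fo(x,y)=\kappa\,\Theta(x,y)\sum_{[\psi]}V(\psi),\]
where the sum is over the non-central finite-order classes.

It remains to see that there is such a class. Take a hyperelliptic involution of the closed surface of genus $g$, or a half-turn if $g=0$, and remove an invariant set of $p$ points. This gives an element of order two in $\Mod(S)$, which is non-central unless $(g,p)$ is $(2,0)$ or $(1,2)$. In those two cases the center has order two. There we use the rotation of order $10$ of a regular decagon with opposite sides identified, or the rotation of order $4$ of a square torus punctured at its two fixed points.
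\end{proof}

\end{document}
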